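\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\lz}{\mathsf z}
\newcommand{\lw}{\mathsf w}
\newcommand{\lp}{\mathsf p}
\newcommand{\lr}{\mathsf q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
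\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sZ}{\mathscr Z}
\DeclareMathOperator{\dist}{dist}

\title{Rough sheets of arbitrary H\"older regularity and mixed hyperbolic SPDEs beyond the Young regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a rough path theory for hyperbolic equations in $d\ge2$ parameters driven by a field of arbitrary H\"older regularity $\beta>0$. We use it to solve mixed equations which contain both a rough term and a Walsh integral with a Lipschitz coefficient. The mixed equation is globally well-posed when the rough term is linear. When it is non-linear, we obtain local solutions for drivers built from Hilbert space valued rough paths. For $d=2$ this class contains a lift of every field of regularity above $1/4$. Our rough sheets have infinitely many levels, and we prove that this is unavoidable: for $\beta<1/2$, no finite number of levels determines the solution.
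\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rough sheets and hyperbolic SPDEs}

Lyons' theorem \cite{Lyo98} states that the solution of a differential equation driven by a $\beta$-H\"older path depends continuously on the first $\lfloor1/\beta\rfloor$ iterated integrals of the path, however small $\beta>0$ is. For $\beta>1/3$, Friz, Hocquet and L\^e \cite{FHL21} showed that an It\^o term with a Lipschitz coefficient can be added to such an equation. We study the counterparts of these two results for
\begin{equation}\label{eq:main}
u(x)=v(x)+\int_{[0,x]}\sigma(u(y))\,W(dy)+\int_{[0,x]}g(y,u(y))\,Z(dy),\qquad x\in Q=[0,1]^d.
\end{equation}
Here $d\ge2$, $W$ is a white noise, $Z$ is a deterministic field with $\beta$-H\"older rectangular increments, and $v$ carries the boundary values. This is the integral form of an equation for $\partial_1\cdots\partial_du$. For $d=2$ it is a wave equation in null coordinates.

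For $\beta>1/2$ and $\sigma=0$, equation \eqref{eq:main} can be treated by Young integration \cite{QT07,Har21}. Bellingeri and Kern \cite{BK24} solved the mixed equation for $\beta>1/2$ and $g(y,u)=f(y)u$ with a stochastic reconstruction theorem. They ask whether $g$ can be non-linear, and whether $\beta\le1/2$ can be reached. They point out that the second question is a long-standing problem even without the stochastic term. Chouk and Gubinelli \cite{CG14} introduced rough sheets with this equation in mind. Their theory gives integrals and a change of variables formula, see also \cite{CT15,HT26}, but it does not solve the equation.

Several related problems are understood. Chapouto, Li and Oh \cite{CLO26} solve wave equations with multiplicative noise path by path, using rough paths in the time variable. In one space dimension they reach noises arbitrarily close to space-time white noise, which they identify as the limit of the one-parameter framework. A bi-parameter analysis of wave maps with Brownian data is carried out in \cite{BLS24}. For $Z(x)=\langle X(x_1),Y(x_2)\rangle$, the linear deterministic equation is solved by the signature kernel of $X$ and $Y$ \cite{SCFLY21}, and two-parameter integrals against a pair of rough paths are studied in \cite{GH19,CP23}.

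We give a solution theory for every $\beta>0$ and every $d\geq 2$. Fix $\beta\in(0,1/2]$ and put $N=\lfloor1/\beta\rfloor$. We call a field \emph{regular} if $Z(x)=\int_{[0,x]}\zeta$ with $\zeta$ continuous. For such a field \eqref{eq:main} has its classical meaning.

\begin{definition}\label{def:sheet}
A \emph{cell} in $[0,1]^n$ is given by a partition of $\{1,\dots,n\}$ into ordered blocks $c=(j_1,\dots,j_k)$, and by an interval $[s_c,t_c]\subset[0,1]$ for each block. It is the set
\[
A=\{r: s_c<r_{j_1}<\dots<r_{j_k}<t_c\text{ for every block }c\},
\]
and its \emph{size} is $\omega(A)=\prod_c(t_c-s_c)^{\beta\,\#c}$. A \emph{diagram of order $n$} is a $d$-tuple $D=(A_1,\dots,A_d)$ of such cells, and the indices $1,\dots,n$ are its \emph{vertices}. We put $\omega(D)=\prod_i\omega(A_i)$ and, for regular $Z$,
\[
Z(D)=\int_{A_1\times\dots\times A_d}\ \prod_{j=1}^n\zeta(r^1_j,\dots,r^d_j)\,dr^1\cdots dr^d .
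\]
A cell or a diagram is \emph{short} if each block has at most $N$ elements. For $R>0$ let
\[
\varrho_R(Z,Z')=\sup_{n\ge1}\ \sup_{D\text{ short of order }n}\frac{|Z(D)-Z'(D)|}{R^n\,\omega(D)} .
\]
We write $\sZ_R$ for the completion of the set of regular fields with $\varrho_R(Z,0)\le1$. A \emph{$\beta$-rough sheet} is an element of some $\sZ_R$.
\end{definition}

The diagrams of order one give the rectangular increments of a field $Z\in C^\beta$, and we say that the rough sheet \emph{lifts} $Z$. Integrals of the form $Z(D)$ also make up the signature of a field, see \cite{DEHT24}. If $d=1$ or $N=1$, then $Z(D)$ is a product of integrals of order at most $N$, and the condition $\varrho_R(Z,0)\le1$ is the usual rough path or H\"older bound. In general there is no such factorisation. A vertex can share a block with one vertex in the first direction and with another vertex in the second, so short blocks can form arbitrarily long chains.

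Our first result is a multiparameter version of Lyons' theorem. We write $\cV$ for the functions on $Q$ whose derivatives $\prod_{i\in\theta}\partial_i$, $\theta\subset\{1,\dots,d\}$, are continuous, normed by the largest of their sup norms.

\begin{theorem}\label{thm:rough}
Let $\sigma=0$, let $g=g(u)$ be smooth, and let $R,L>0$. There are $T\in(0,1]$ and $C>0$ with the following property. For all regular $Z,Z'\in\sZ_R$ and all $v,v'$ with $\|v\|_\cV,\|v'\|_\cV\le L$, the solutions of \eqref{eq:main} exist on $[0,T]^d$ and
\[
\|u-u'\|_{C^\beta([0,T]^d)}\le C\big(\varrho_R(Z,Z')+\|v-v'\|_\cV\big).
\]
In particular the solution map has a unique continuous extension to $\sZ_R$.
\end{theorem}

The next theorem treats the equation of \cite{BK24}, with a deterministic coefficient $f$, at every regularity. It is global: there is no smallness condition, so any other cube is covered by scaling.

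\begin{theorem}\label{thm:linear}
Let $\sigma$ be Lipschitz, let $g(y,u)=f(y)u$, and let $f,v\in\cV$. For every $R>0$ and $p\in[2,\infty)$, the map sending a regular $Z$ to the solution of \eqref{eq:main} extends uniquely to a Lipschitz map
\[
\sZ_R\longrightarrow L^p(\Omega;C(Q)).
\]
The solution associated with a rough sheet is the unique solution of the Walsh equation \eqref{eq:mild}, whose kernel is bounded and deterministic.
\end{theorem}

For a non-linear $g$ together with a stochastic term we use more structure. Geometric $\beta$-H\"older rough paths $\mathbf X^1,\dots,\mathbf X^d$ in $\ell^2$ define a rough sheet which lifts
\begin{equation}\label{eq:hilbert}
Z(x)=\sum_{a\in\N}X^1_a(x_1)\cdots X^d_a(x_d),
\end{equation}
see Section \ref{sec:paths}. We call such a sheet \emph{Hilbertian}. For $d=2$ these are the drivers of signature kernels.

\begin{theorem}\label{thm:mixed}
Let $\sigma$ be Lipschitz, let $g=g(u)$ be smooth and Lipschitz, and let $v\in\cV$. Let $\mathbf X^1,\dots,\mathbf X^d$ be geometric $\beta$-H\"older rough paths in $\ell^2$. There are an almost surely positive stopping time $\tau$ and a continuous random field $u$ on $[0,\tau]^d$ with the following property. Whenever regular paths $X^i_{(k)}$ converge to $\mathbf X^i$ for each $i$, the solutions $u_{(k)}$ of \eqref{eq:main} driven by the corresponding fields \eqref{eq:hilbert} satisfy
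\[
\sup_{[0,\tau]^d}|u_{(k)}-u|\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

These results place no restriction on the field beyond its H\"older regularity, except in the last theorem.

\begin{theorem}\label{thm:lift}
Let $Z\in C^{\beta_0}(Q)$ vanish on the faces $\{x_i=0\}$.
\begin{enumerate}
\item If $\beta_0>\beta$, then $Z$ is lifted by a $\beta$-rough sheet.
\item If $d=2$ and $\beta_0>\beta+1/4$, then $Z$ is lifted by a Hilbertian $\beta$-rough sheet.
\end{enumerate}
\end{theorem}

Since $\beta>0$ is arbitrary, Theorem \ref{thm:mixed} applies for $d=2$ to a lift of any field of regularity above $1/4$. This contains the range of exponents of \cite{FHL21}, and it addresses both questions of \cite{BK24} at once.

Rough paths and subcritical regularity structures use finitely many iterated integrals, whereas Definition \ref{def:sheet} uses all orders. Our last theorem shows that this cannot be avoided, even for a scalar linear equation.

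\begin{theorem}\label{thm:nogo}
Let $\beta<1/2$ and $n\ge1$. There is a sequence of regular fields $Z_{(k)}$, convergent in some $\sZ_R$, such that
\[
\sup_{D}\frac{|Z_{(k)}(D)|}{\omega(D)}\longrightarrow0,
\]
where $D$ runs over all diagrams of order at most $n$, short or not. Nevertheless, for $g(y,u)=u$, $v=1$ and any Lipschitz $\sigma$, the limit of the solutions differs from the solution with $Z=0$.
\end{theorem}

Hence no continuous solution theory for \eqref{eq:main} can rest on a finite list of iterated integrals, such as the list which suffices for integration in \cite{CG14}.

\begin{remark}
The proof of Theorem \ref{thm:rough} uses controlled paths \cite{Gub04} and modelled distributions \cite{Hairer14}, one direction at a time. The new ingredient is the space of coefficients. A coefficient is a kernel in at most $N$ variables per direction, and it is measured by its cheapest expansion into partially integrated diagrams. Thus expansions have finite length, while the long chains are absorbed into the norm. The smooth functional calculus is obtained from polynomial bounds on exponentials, a classical device in Banach algebras. The stochastic integrals in Section \ref{sec:forcing} are a multiparameter version of the joint lift of a rough path and a Brownian motion \cite{DOR15}.
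\end{remark}

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects an estimate on simplices and the facts we need about rough paths and Walsh integrals. Section \ref{sec:cont} proves Theorem \ref{thm:rough}, in a stronger form which allows an additive forcing. Section \ref{sec:spde} proves Theorems \ref{thm:linear} and \ref{thm:mixed}. Section \ref{sec:examples} builds rough sheets from rough paths and proves Theorems \ref{thm:lift} and \ref{thm:nogo}.

\subsection{Open extensions}

The non-linear results are local, and the solutions there are defined as limits of classical ones. We do not know whether Theorem \ref{thm:mixed} holds for all rough sheets. Our proof uses \eqref{eq:hilbert} to separate the copies of the martingale which occur in one diagram. The lifts of Theorem \ref{thm:lift} are not canonical, just as in one parameter, and we do not study the lifts obtained by mollifying a Gaussian sheet. Finally, \cite{BK24} allows random $f$ and rougher data $v$ when $\beta>1/2$. We have not extended this part of their result.

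\subsection*{Notation}
Points of $Q$ are ordered coordinatewise, and $|x|=\max_ix_i$. For $\theta\subset\{1,\dots,d\}$, we write $\square^\theta_{x,y}$ for the rectangular increment in the directions of $\theta$. The norm of $C^\beta$ is the supremum of $|\square^\theta_{x,y}u|/\prod_{i\in\theta}|x_i-y_i|^\beta$ over all $\theta$, $x$ and $y$. Each $f\in\cV$ is the distribution function of a signed measure $f(dy)$ on $Q$, of total variation at most $2^d\|f\|_\cV$. We put $S_n(s,t)=\{s<r_1<\dots<r_n<t\}$. A prime marks the objects associated with a second set of data. Constants $C$ may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gauges and long simplices}

Let $K$ be the closed absolutely convex hull of a subset of a Banach space $E$. The \emph{gauge generated} by this subset is
\[
\|a\|=\inf\{\lambda>0:a\in\lambda K\}\in[0,\infty].
\]
It is a lower semicontinuous seminorm on $E$, possibly infinite. Its triangle inequality therefore extends to series and integrals which converge in $E$. A bound in terms of gauges for a continuous multilinear map need only be checked on generators.

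We will use Chen's relation in the form
\begin{equation}\label{eq:chen}
S_n(s,t)=\bigsqcup_{j=0}^nS_j(s,r)\times S_{n-j}(r,t)\qquad\text{up to a null set},\quad s\le r\le t .
\end{equation}
Let $\|\cdot\|_*$ be the gauge generated in $L^1([0,1]^n)$ by the functions $\one_A/\omega(A)$, where $A$ is a short cell. The next lemma is a form of the extension theorem of \cite{Lyo98}.

\begin{lemma}\label{lem:simplex}
Let $a\in[0,1]^n$, $s\le t$ and $\bar t\le t$. Put $A=S_n(s,t)\cap\{r\ge a\}$. Then, with $C=C(\beta)$,
\[
\|\one_A\|_*\le C^nn^{-n\beta},\qquad
\|\one_{A\cap\{r_n>\bar t\}}\|_*\le C^nn^{-(n-1)\beta}(t-\bar t)^\beta .
\]
\end{lemma}

\begin{proof}
A product of short cells is a short cell, so the gauge is submultiplicative under tensor products. Let $b_n$ be the supremum of $\|\one_{S_n(s,t)}\|_*/(t-s)^{n\beta}$ over $s<t$. Then $b_n\le1$ for $n\le N$.

For $n>N$, apply \eqref{eq:chen} at the midpoint, and repeat this for the two terms $j=0$ and $j=n$. The total volume of the simplices that remain tends to zero. Since $n\beta>1$, we obtain
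\[
b_n\le\sum_{l\ge0}2^l2^{-(l+1)n\beta}\sum_{j=1}^{n-1}b_jb_{n-j}\le c\sum_{j=1}^{n-1}b_jb_{n-j},
\qquad c=\max\Big\{1,\frac1{2^{(N+1)\beta}-2}\Big\}.
\]
Comparison with the Catalan numbers gives $b_n\le(4c)^n$.

Now cut $[s,t]$ at $\bar t$, at the points $a_j$ and at the multiples of $1/n$. This gives at most $2n+1$ intervals, each of length at most $1/n$. By \eqref{eq:chen}, $A$ is a disjoint union of at most $\binom{3n}n\le8^n$ products of simplices over these intervals. Each product has gauge at most $(4c)^nn^{-n\beta}$. The second set is the union of those products whose last variable lies in a subinterval of $[\bar t,t]$.
\end{proof}

\subsection{Rough paths in sequence spaces}\label{sec:paths}

A \emph{regular path} is a $C^1$ map $X\colon[0,1]\to\R^\N$ which starts at zero and has finitely many non-zero coordinates. Its level $k$ is the array
\[
\X_{s,t}(a_1,\dots,a_k)=\int_{S_k(s,t)}\dot X_{a_1}(r_1)\cdots\dot X_{a_k}(r_k)\,dr .
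\]
For $q\in\{1,2\}$ put
\[
\dist_q(X,X')=\max_{1\le k\le N}\ \sup_{s<t}\frac{\|\X_{s,t}-\X'_{s,t}\|_{\ell^q(\N^k)}}{(t-s)^{k\beta}} .
\]
A \emph{geometric $\beta$-H\"older rough path in $\ell^q$} is a limit of regular paths for this metric. We recall three facts.
\begin{itemize}
\item[(F1)] A rough path has a unique multiplicative extension to all levels with the same H\"older scaling. Each level depends continuously on the rough path, in the corresponding H\"older norm \cite{Lyo98}.
\item[(F2)] In finite dimension, a weakly geometric $\beta_1$-H\"older rough path is a geometric $\beta$-H\"older rough path if $\beta<\beta_1$ \cite[Chapter 8]{FV10}.
\item[(F3)] If $1/\beta_1\notin\N$, every $\beta_1$-H\"older path in a Banach space is the first level of a weakly geometric $\beta_1$-H\"older rough path \cite{LV07}. We use this for $\ell^q$, with the tensor norms $\ell^q(\N^k)$.
\end{itemize}

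\begin{lemma}\label{lem:LV}
Let $\beta_1>\beta$ and $q\in\{1,2\}$. Every $\beta_1$-H\"older path in $\ell^q$ starting at zero is the first level of a geometric $\beta$-H\"older rough path in $\ell^q$.
\end{lemma}

\begin{proof}
We may assume $1/\beta_1\notin\N$. Lift the path by (F3), extend it to level $N$ by (F1), and set all but the first $m$ coordinates to zero. The resulting rough paths satisfy the same $\beta_1$-H\"older bounds. They converge uniformly as $m\to\infty$, because each level has compact range. By interpolation they converge for $\dist_q$. Each of them is geometric by (F2).
\end{proof}

The following inequality is of the type studied in \cite{Fin92}.

\begin{lemma}\label{lem:contract}
Let $T_1,\dots,T_m$ be square-summable arrays, each indexed by some of the labels $a_1,\dots,a_n\in\N$. Multiply them, and sum over a set of labels each of which occurs in at least two arrays. The resulting array has $\ell^2$ norm at most $\prod_l\|T_l\|_{\ell^2}$.
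\end{lemma}

\begin{proof}
For $m=2$ this follows from the Cauchy--Schwarz inequality. For $m>2$, replace $T_1$ and $T_2$ by their product, summed over those of the chosen labels which occur in no other array. Every remaining chosen label still occurs in two arrays, and we conclude by induction.
\end{proof}

Let $X^1,\dots,X^d$ be regular paths and define $Z$ by \eqref{eq:hilbert}. For every diagram of order $n$,
\begin{equation}\label{eq:ZD}
Z(D)=\sum_{a\in\N^n}\ \prod_{i=1}^d\ \prod_{c\text{ block of }A_i}\X^i_{s_c,t_c}(a|_c).
\end{equation}
Each label occurs in $d\ge2$ factors, and there are at most $nd$ factors. Suppose that, for some $\kappa\ge1$ and all $i$,
\begin{equation}\label{eq:kappa}
\dist_2(X^i,0)\le\kappa,\qquad\dist_2(X'^i,0)\le\kappa,\qquad\dist_2(X^i,X'^i)\le\eps .
\end{equation}
For short $D$, Lemma \ref{lem:contract} and a telescoping sum give
\[
|Z(D)|\le\kappa^{nd}\omega(D),\qquad|Z(D)-Z'(D)|\le nd\,\eps\,\kappa^{nd}\omega(D).
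\]
Thus $Z,Z'\in\sZ_R$ and $\varrho_R(Z,Z')\le\eps$ for $R=(2\kappa)^d$. Passing to the limit defines the Hilbertian sheets.

\subsection{Stochastic integrals}

Let $(\cG_t)$ be the completed filtration generated by the restrictions of $W$ to $[0,t]^d$. Stopping times refer to this filtration. A continuous random field $\phi$ is \emph{adapted} if $\phi(y)$ is $\cG_{|y|}$-measurable for every $y$.

Let $h$ be a bounded deterministic function with values in a Hilbert space, supported in a box $I$ of volume $|I|$. For $p\ge2$, the Burkholder--Davis--Gundy and H\"older inequalities give
\begin{equation}\label{eq:BDG}
\E\sup_{s\le t}\Big\|\int_{[0,s]^d}h\phi\,dW\Big\|^p\le C_p\|h\|_\infty^p\,|I|^{p/2-1}\int_{I\cap[0,t]^d}\E|\phi(y)|^p\,dy .
\end{equation}
For regular $Z$ and Lipschitz coefficients, Picard iteration gives a unique continuous adapted solution of \eqref{eq:main}, see \cite{Wal86}. By Gronwall's lemma uniqueness is local: two such fields which solve the equation on $[0,S]^d$, for a stopping time $S$, agree there.

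\section{The continuity theorem}\label{sec:cont}

\subsection{Forced diagrams and main statement}

We consider the deterministic equation
\begin{equation}\label{eq:forced}
u(x)=v(x)+w(x)+\int_{[0,x]}g(u(y))\zeta(y)\,dy,
\end{equation}
where for now $w(x)=\int_{[0,x]}\dot w$ is regular. In Section \ref{sec:spde} the role of $w$ will be played by the Walsh integral. Fix exponents
\[
1-\beta<\gamma<N\beta,\qquad\alpha=\gamma/2 .
\]
This is possible since $(N+1)\beta>1$. Note that $\beta<\gamma<1$ and $\alpha<1/2$.

A \emph{forced diagram} is a diagram whose vertices have a type, $\lz$ or $\lw$. The \emph{weight} of $\lz$ is $\beta$ and that of $\lw$ is $\alpha$. In the size $\omega(D)$, the exponent of a block is now the sum of the weights of its vertices. The \emph{value} $[D]$ is defined like $Z(D)$, with $\dot w$ in place of $\zeta$ at the $\lw$-vertices. A forced diagram is \emph{short} if each block has at most $N$ vertices of type $\lz$ and at most one of type $\lw$. We write $n$ and $m$ for the numbers of vertices of the two types.

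\begin{theorem}\label{thm:forced}
Let $g$ be smooth, $R>0$ and $L\ge1$. There are $T\in(0,1]$ and $C>0$ such that the following holds for every $\eps>0$. Let $(Z,w,v)$ and $(Z',w',v')$ be two sets of data, with $Z,Z',w,w'$ regular. Assume that for every short forced diagram
\begin{equation}\label{eq:hyp}
|[D]|,\ |[D]'|\le R^nL^m\omega(D),\qquad|[D]-[D]'|\le\eps R^nL^m\omega(D),
\end{equation}
and that $\|v\|_\cV,\|v'\|_\cV\le L$ and $\|v-v'\|_\cV\le\eps L$. Then the solutions of \eqref{eq:forced} exist on $[0,T]^d$, and there
\[
|u|,\ |u'|\le4L+1,\qquad|u-u'|\le(4L+1)\eps .
\]
If $w=w'=0$, then also $\|u-u'\|_{C^\beta([0,T]^d)}\le C\eps$.
\end{theorem}

Theorem \ref{thm:rough} is the case $w=w'=0$.

To treat both sets of data at once, let $\cB=\mathbb C^2$, with the coordinatewise product and the submultiplicative norm
\[
\|(b,b')\|_\cB=\max(|b|,|b'|)+\eps^{-1}|b-b'| .
\]
From now on we regard $\zeta$, $\dot w$, $v$ and $[D]$ as $\cB$-valued. In the next three subsections we assume that, for some $R_0,L_0>0$,
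\begin{equation}\label{eq:hypB}
\|[D]\|_\cB\le R_0^nL_0^m\,\omega(D)\qquad\text{for every short forced diagram }D.
\end{equation}
The constants in these subsections depend only on $d$, $\beta$ and $\gamma$.

\subsection{Jets and their norms}

Let $\cP$ be the set of words in $\lz,\lw$ whose total weight $|\lp|$ is less than $\gamma$, including the empty word $\emptyset$. Let $\cP\lz$ be the set of words obtained from these by appending $\lz$. A word in $\cP\cup\cP\lz$ has at most $N$ letters $\lz$ and at most one letter $\lw$.

For $\mathbf p=(\lp_1,\dots,\lp_d)\in(\cP\cup\cP\lz)^d$, let $\cC_{\mathbf p}$ be the space of continuous $\cB$-valued functions with one variable in $[0,1]$ for each letter of each $\lp_i$. The variables of $\lp_i$ are said to belong to direction $i$. When all words are empty we get $\cC_\emptyset=\cB$. A \emph{jet} is an element of
\[
\cC=\bigoplus_{\mathbf p\in\cP^d}\cC_{\mathbf p}.
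\]
In a single direction, one should think of a jet at the point $s$ as the local expansion
\[
t\mapsto a_\emptyset+\int_s^ta_\lz(r)\,dr+\int_{S_2(s,t)}a_{\lz\lz}(r)\,dr+\cdots .
\]
We use three operations.

\emph{Contraction.} If $\lp_i$ begins with $\lr$, then $\Gamma^{i,\lr}_{s,t}$ integrates the variables of this prefix, in their order, over the simplex in $[s,t]$, and removes the prefix from the word. It is zero on the other components, and it is the identity if $\lr=\emptyset$. Put $\Gamma^i_{s,t}=\sum_\lr\Gamma^{i,\lr}_{s,t}$. Contractions in different directions commute, and \eqref{eq:chen} gives
\begin{equation}\label{eq:cocycle}
\Gamma^i_{r,t}\Gamma^i_{s,r}=\Gamma^i_{s,t}.
\end{equation}

\emph{Product.} Let $a\in\cC_{\mathbf p}$ and $b\in\cC_{\mathbf q}$ be jets. If $|\lp_i|+|\lr_i|\ge\gamma$ for some $i$, put $ab=0$. Otherwise $ab$ is the sum of the function $a\otimes b$ over all ways of shuffling $\lp_i$ with $\lr_i$ for every $i$, each variable staying attached to its letter. This makes $\cC$ a commutative algebra, in which a jet with vanishing $\emptyset$-component is nilpotent. The shuffle identity for integrals over simplices gives
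\begin{equation}\label{eq:mult}
\Gamma^i_{s,t}(ab)=(\Gamma^i_{s,t}a)(\Gamma^i_{s,t}b)\qquad\text{if }|\lp_i|+|\lr_i|<\gamma .
\end{equation}

\emph{Multiplication by the driver.} For a jet $a$, we obtain $\Xi a$ by appending $\lz$ to all $d$ words and multiplying by $\zeta$, evaluated at the $d$ new variables.

An \emph{open diagram of shape $\mathbf p$} is defined like a short forced diagram, with one change. In each direction $i$, one distinguished block, possibly empty, carries no interval, and the types of its vertices spell $\lp_i$. The coordinates in the distinguished blocks are not integrated, so that $[D]\in\cC_{\mathbf p}$. Only the other blocks contribute to $\omega(D)$. The diagram without vertices has value and size $1$.

On $\cC_{\mathbf p}$, with the topology of uniform convergence, let $\|\cdot\|$ be the gauge generated by
\[
\frac{b\,[D]}{R_0^nL_0^m\,\omega(D)},\qquad\|b\|_\cB\le1,\quad D\text{ open of shape }\mathbf p .
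\]
On direct sums we take the maximum over the components.

\begin{lemma}\label{lem:gauge}
On $\cC_\emptyset$ the gauge equals $\|\cdot\|_\cB$. Moreover,
\[
\|\Gamma^{i,\lr}_{s,t}a\|\le(t-s)^{|\lr|}\|a\|,\qquad\|ab\|\le C\|a\|\|b\|,\qquad\|\Xi a\|\le R_0\|a\| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hypB}, the generators in $\cC_\emptyset$ lie in the unit ball of $\cB$. The diagram without vertices produces the whole ball.

The three operations are continuous for uniform convergence, so it suffices to consider generators. A contraction turns a prefix of a distinguished block into an ordinary block. This block is short, and it multiplies the size by $(t-s)^{|\lr|}$. A product of two open diagrams is a sum of boundedly many open diagrams, namely their disjoint union with the distinguished blocks shuffled. The sizes multiply. Finally, $\Xi$ adds one vertex of type $\lz$ and leaves the size unchanged.
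\end{proof}

Let $F\colon Q\to\cC$ be continuous for the uniform topology. Put
\[
\Delta^i_{s,t}F=F|_{x_i=t}-\Gamma^i_{s,t}F|_{x_i=s}.
\]
A \emph{test in direction $i$} is one of the linear maps
\begin{equation}\label{eq:tests}
F\mapsto F_\lp|_{x_i=t},\qquad F\mapsto(t-s)^{|\lp|-\gamma}(\Delta^i_{s,t}F)_\lp,
\end{equation}
where $\lp\in\cP$ and $s<t$. The subscript selects the components whose $i$-th word is $\lp$. Operations in different directions act on different variables, so they commute. For $0\le j\le d$ and continuous $F\colon[0,1]^j\to\cC$ we define
\[
\|F\|_j=\sup\|\Lambda_1\cdots\Lambda_jF\|,
\]
the supremum being over all tests $\Lambda_i$ in direction $i\le j$. These seminorms are lower semicontinuous for uniform convergence.

\subsection{Products and composition}

We call $F$ real if its components take values in $\R^2\subset\cB$.

\begin{proposition}\label{prop:algebra}
For $0\le j\le d$ there are constants $C$ and $k_j$ such that
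\[
\|FH\|_j\le C\|F\|_j\|H\|_j,\qquad\|e^{\ii\lambda F}\|_j\le C(1+|\lambda|\,\|F\|_j)^{k_j},
\]
where in the second bound $F$ is real and $\lambda\in\R$.
\end{proposition}

\begin{proof}
Let $j=0$. The product bound is in Lemma \ref{lem:gauge}. We have $e^{\ii\lambda F}=e^{\ii\lambda F_\emptyset}e^{\ii\lambda(F-F_\emptyset)}$. The first factor has norm at most $1+|\lambda|\|F_\emptyset\|_\cB$, because $F_\emptyset$ is real and the gauge on $\cC_\emptyset$ is $\|\cdot\|_\cB$. The second factor is a polynomial of bounded degree, by nilpotency.

Assume the result for $j-1$. Fix $s<t$, and write $\delta=t-s$, $\Gamma=\Gamma^j_{s,t}$ and $\Delta=\Delta^j_{s,t}$. For $a\colon[0,1]^{j-1}\to\cC$ put
\[
\|a\|_{(\delta)}=\max_{\lp\in\cP}\delta^{|\lp|}\|a_\lp\|_{j-1}\le\|a\|_{j-1},
\]
where $\lp$ is the word in direction $j$. View $F$ as a path $F(t)=F|_{x_j=t}$. Then $\|F\|_j$ is the supremum of the quantities $\|F(t)\|_{j-1}$ and $\delta^{-\gamma}\|\Delta F\|_{(\delta)}$. The induction hypothesis and Lemma \ref{lem:gauge} give
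\[
\|ab\|_{(\delta)}\le C\|a\|_{(\delta)}\|b\|_{(\delta)},\qquad\|\Gamma a\|_{(\delta)}\le C\|a\|_{(\delta)}.
\]
We also have
\begin{equation}\label{eq:defect}
\|(\Gamma a)(\Gamma b)-\Gamma(ab)\|_{(\delta)}\le C\delta^\gamma\|a\|_{j-1}\|b\|_{j-1}.
\end{equation}
To see this, take $a=a_\lp$ and $b=b_\lr$. If $|\lp|+|\lr|<\gamma$, the left side vanishes by \eqref{eq:mult}. Otherwise $ab=0$, and the two previous bounds produce the factor $\delta^{|\lp|+|\lr|}\le\delta^\gamma$.

The product bound now follows from
\[
\Delta(FH)=(\Delta F)H(t)+(\Gamma F(s))\,\Delta H+\big[(\Gamma F(s))(\Gamma H(s))-\Gamma(F(s)H(s))\big].
\]
For the exponential, write $E_\nu=e^{\ii\nu F}$. Differentiating $\nu\mapsto(\Gamma E_\nu(s))E_{\lambda-\nu}(t)$ gives
\[
\Delta E_\lambda=\ii\int_0^\lambda\big[F(t)\,\Gamma E_\nu(s)-\Gamma(F(s)E_\nu(s))\big]E_{\lambda-\nu}(t)\,d\nu .
\]
The bracket is the sum of $(\Delta F)\,\Gamma E_\nu(s)$ and a term of the form \eqref{eq:defect}. Hence
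\[
\|\Delta E_\lambda\|_{(\delta)}\le C\delta^\gamma|\lambda|\,\|F\|_j\,(1+|\lambda|\,\|F\|_j)^{2k_{j-1}},
\]
and we may take $k_j=2k_{j-1}+1$.
\end{proof}

For $g\in C_c^\infty(\R)$ and real $F$, write $g(r)=\int\hat g(\lambda)e^{\ii\lambda r}d\lambda$ and define
\[
g(F)=\int\hat g(\lambda)e^{\ii\lambda F}\,d\lambda=\sum_{k\ge0}\frac{g^{(k)}(F_\emptyset)}{k!}(F-F_\emptyset)^k .
\]
The sum is finite. The field $g(F)$ is real and continuous, and its $\emptyset$-component is $g(F_\emptyset)$. Proposition \ref{prop:algebra} gives
\begin{equation}\label{eq:comp}
\|g(F)\|_d\le C_g(1+\|F\|_d)^{k_d},
\end{equation}
where $C_g$ depends only on $g$, $d$, $\beta$ and $\gamma$.

\subsection{Integration}

\begin{proposition}\label{prop:int}
There is a linear map $\mathcal I$ on continuous fields of jets, preserving real fields, such that
\[
(\mathcal IF)_\emptyset(x)=\int_{[0,x]}F_\emptyset(y)\zeta(y)\,dy,\qquad\|\mathcal IF\|_d\le CR_0\|F\|_d .
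\]
\end{proposition}

\begin{proof}
We pass through fields whose words lie in $\cP\lz$ in some directions and in $\cP$ in the others. In a direction of the first kind, tests are defined by \eqref{eq:tests} with $\lp\in\cP\lz$, and with $\gamma+\beta$ in place of $\gamma$. The seminorm $\|\cdot\|_d$ is defined accordingly.

The field $\Xi F$ is of the first kind in all directions. Contractions which do not reach the last letter commute with $\Xi$, and $|\lp\lz|-\gamma-\beta=|\lp|-\gamma$. Hence $\|\Xi F\|_d\le R_0\|F\|_d$.

Let $H$ be of the first kind in direction $i$. Displaying only the variables of that direction, define $\cJ^iH$ by
\[
(\cJ^iH)_\emptyset(t)=\int_0^tH_\lz(r;r)\,dr,\qquad(\cJ^iH)_\lp=H_\lp\quad\text{for }\lp\in\cP\cap\cP\lz,
\]
with all other components zero. In $H_\lz(r;r)$, both the base point $x_i$ and the variable of the letter equal $r$. The field $\cJ^iH$ is of the second kind in direction $i$. We claim that
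\begin{equation}\label{eq:J}
\|\cJ^iH\|_d\le C\|H\|_d .
\end{equation}
Then $\mathcal I=\cJ^1\cdots\cJ^d\,\Xi$ has the stated properties.

The map $\cJ^i$ commutes with tests in the other directions. Applying these tests first, and normalising, we are left with a continuous path $H$ such that
\[
\|H_\lp(t)\|\le1,\qquad\|(\Delta_{s,t}H)_\lp\|\le(t-s)^{\gamma+\beta-|\lp|},\qquad\lp\in\cP\lz .
\]
Put $\mu_{s,t}=(\Gamma_{s,t}H(s))_\emptyset$. For $s<r<t$, the relation \eqref{eq:cocycle} gives
\[
\mu_{s,t}-\mu_{s,r}-\mu_{r,t}=-\sum_{\lp\in\cP\lz}\Gamma^\lp_{r,t}(\Delta_{s,r}H)_\lp .
\]
By Lemma \ref{lem:gauge}, this has gauge at most $C(t-s)^{\gamma+\beta}$. Since $\gamma+\beta>1$, the same bound holds for the difference between $\mu_{s,t}$ and the sum of $\mu$ over the partition of $[s,t]$ into $2^l$ equal parts, uniformly in $l$.

These sums converge uniformly to $\int_s^tH_\lz(r;r)\,dr$. Indeed $H$ is continuous, and words with at least two letters contribute $O((t-s)^2)$ to $\mu_{s,t}$ in the uniform norm. By lower semicontinuity,
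\begin{equation}\label{eq:sewing}
\Big\|\int_s^tH_\lz(r;r)\,dr-\mu_{s,t}\Big\|\le C(t-s)^{\gamma+\beta}.
\end{equation}
Taking $s=0$ bounds $(\cJ^iH)_\emptyset(t)$.

It remains to bound $(\Delta_{s,t}\cJ^iH)_\lp$ for $\lp\in\cP$. It vanishes unless $\lp$ is empty or ends with $\lz$. In these two cases it equals, respectively, the expression in \eqref{eq:sewing} or $(\Delta_{s,t}H)_\lp$, plus the contribution
\[
\sum_{\lr:\ \lr\lp\in\cP\lz,\ |\lr\lp|\ge\gamma}\Gamma^\lr_{s,t}H_{\lr\lp}(s)
\]
of the discarded words. Every term has gauge at most $C(t-s)^{\gamma-|\lp|}$. This proves \eqref{eq:J}.
\end{proof}

\subsection{Proof of the continuity theorem}

\begin{proof}[Proof of Theorem \ref{thm:forced}]
Replace $g$ by a function in $C_c^\infty$ which agrees with it on $[-4L-2,4L+2]$. The bound on $u$ will show that this does not affect the solution.

Rescale $[0,T]^d$ to $Q$. The bounds on $v$ are preserved. The size of a diagram is multiplied by $T^{d(n\beta+m\alpha)}$, so \eqref{eq:hyp} implies \eqref{eq:hypB} with
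\[
R_0=2T^{d\beta}R,\qquad L_0=2L .
\]

Regard $v$ as a field of jets with only an $\emptyset$-component. Since $\gamma<1$, we have $\|v\|_d\le2L$. Regard $\dot w$ as an element of $\cC_{(\lw,\dots,\lw)}$. It is the value of an open diagram with one vertex, so $\|\dot w\|\le L_0$. Put
\[
\mathbf w(x)=\Gamma^1_{0,x_1}\cdots\Gamma^d_{0,x_d}\dot w .
\]
Then $\mathbf w_\emptyset=w$, and $\Delta^i_{s,t}\mathbf w=0$ by \eqref{eq:cocycle}. Hence $\|\mathbf w\|_d\le2L$.

Define $U_0=v+\mathbf w$ and $U_{k+1}=U_0+\mathcal I g(U_k)$. Choose $T$ so small that
\[
CR_0C_g(4L+2)^{k_d}\le1,
\]
with the constants of Proposition \ref{prop:int} and \eqref{eq:comp}. This choice does not depend on $\eps$ or on the data. By induction, $\|U_k\|_d\le4L+1$ for all $k$.

The $\emptyset$-components of $U_k$ are the classical Picard iterates for the two equations \eqref{eq:forced}. They converge uniformly to $(u,u')$. By Lemma \ref{lem:gauge} we get $\|(u(x),u'(x))\|_\cB\le4L+1$, which is the first assertion.

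If $w=w'=0$, the components of $U_k$ which contain the letter $\lw$ vanish. In each direction we have
\[
F_\emptyset|_{x_i=t}-F_\emptyset|_{x_i=s}=(\Delta^i_{s,t}F)_\emptyset+\sum_{\lr\ne\emptyset}\Gamma^{i,\lr}_{s,t}F_\lr|_{x_i=s}.
\]
For $F=U_k$, each term is a test followed by a contraction, multiplied by a constant, and it gains a factor $(t-s)^\beta$. Using this in all directions of $\theta$ gives
\[
\|\square^\theta_{x,y}(U_k)_\emptyset\|_\cB\le C(4L+1)\prod_{i\in\theta}|x_i-y_i|^\beta .
\]
Let $k\to\infty$ and undo the scaling.
\end{proof}

\section{Application to the mixed SPDE}\label{sec:spde}

\subsection{The linear rough term}

Let $g(y,u)=f(y)u$ and let $Z$ be regular. Put
\[
G_n(x,y)=\int_{y\le z_1\le\dots\le z_n\le x}\ \prod_{j=1}^nf(z_j)\zeta(z_j)\,dz,\qquad
G(x,y)=\one_{\{y\le x\}}+K(x,y),\quad K=\sum_{n\ge1}G_n .
\]
Iterating the linear term in \eqref{eq:main} and using the stochastic Fubini theorem, we find that the solution satisfies
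\begin{equation}\label{eq:mild}
u(x)=\int_QG(x,y)\,v(dy)+\int_QG(x,y)\sigma(u(y))\,W(dy).
\end{equation}

\begin{proposition}\label{prop:riemann}
For regular $Z,Z'\in\sZ_R$, the series defining $K$ converges uniformly in $x$, $y$ and $Z$, and
\[
|K(x,y)|\le C,\qquad|K(x,y)-K(\bar x,y)|\le C|x-\bar x|^\beta .
\]
The function $K-K'$ satisfies the same bounds with $C\varrho_R(Z,Z')$ in place of $C$. The constant depends only on $d$, $\beta$, $R$ and $\|f\|_\cV$.
\end{proposition}

\begin{proof}
Write $f(z_j)=\int\one_{\{a_j\le z_j\}}f(da_j)$. For fixed $a_1,\dots,a_n$, the domain of integration in $G_n$ is a product of $d$ sets of the kind considered in Lemma \ref{lem:simplex}. The multilinear form
\[
(h_1,\dots,h_d)\mapsto\int h_1(r^1)\cdots h_d(r^d)\prod_{j=1}^n\zeta(r^1_j,\dots,r^d_j)\,dr
\]
is continuous on $L^1([0,1]^n)^d$. It is bounded by $R^n$ on the generators of $\|\cdot\|_*$. Therefore
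\[
|G_n(x,y)|\le(CR\|f\|_\cV)^nn^{-nd\beta}.
\]
If $\bar x\le x$ differ in one coordinate, the second bound of Lemma \ref{lem:simplex} gives
\[
|G_n(x,y)-G_n(\bar x,y)|\le(CR\|f\|_\cV)^nn^{-(n-1)d\beta}|x-\bar x|^\beta .
\]
Both bounds are summable in $n$. The difference of the forms associated with $Z$ and $Z'$ is bounded by $R^n\varrho_R(Z,Z')$ on generators, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Proposition \ref{prop:riemann}, the kernel $K$ extends by continuity to $\sZ_R$, with the same bounds. For each such kernel, \eqref{eq:mild} has a unique continuous adapted solution, by Picard iteration and Kolmogorov's criterion. Gronwall's lemma gives $\sup_x\|u(x)\|_{L^p}\le C$.

For two rough sheets at distance $\varrho$ we have
\[
(u-u')(x)=\int(K-K')(x,y)\big[v(dy)+\sigma(u'(y))W(dy)\big]+\int G(x,y)\big[\sigma(u(y))-\sigma(u'(y))\big]W(dy).
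\]
By \eqref{eq:BDG} and Gronwall's lemma, $\sup_x\|(u-u')(x)\|_{L^p}\le C\varrho$. Since $\beta\le1/2$, we also have
\[
\|G(x,\cdot)-G(\bar x,\cdot)\|_{L^2(Q)}\le C|x-\bar x|^\beta .
\]
The Burkholder--Davis--Gundy and Minkowski inequalities then give
\[
\|(u-u')(x)-(u-u')(\bar x)\|_{L^p}\le C\varrho\,|x-\bar x|^\beta .
\]
For $p>d/\beta$, Kolmogorov's criterion yields $\big\|\sup_Q|u-u'|\big\|_{L^p}\le C\varrho$. Smaller values of $p$ follow.
\end{proof}

\subsection{Forcing a Hilbertian sheet}\label{sec:forcing}

Let $X^i$ and $X'^i$ be regular paths satisfying \eqref{eq:kappa}, and define $Z$ and $Z'$ by \eqref{eq:hilbert}. We show that \eqref{eq:hyp} follows from a bound on a family of \emph{linear} functionals of $w$. The reason is that a short block contains at most one $\lw$-vertex.

A $\lw$-vertex of a short forced diagram lies in one block in each direction. Its \emph{pattern} $P$ consists of these $d$ ordered blocks, up to a renaming of the vertices. There are finitely many patterns. Let $b_i$ and $e_i$ be the lists of $\lz$-vertices before and after the $\lw$-vertex in direction $i$. For a box $I=\prod_i[s_i,t_i]$ put
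\[
h_{P,I}(y)=\one_I(y)\sum\ \prod_{i=1}^d\frac{\X^i_{s_i,y_i}(a|_{b_i})\,\X^i_{y_i,t_i}(a|_{e_i})}{(t_i-s_i)^{\beta(\#b_i+\#e_i)}} .
\]
The sum runs over the labels of those $\lz$-vertices which belong to all $d$ blocks. Thus $h_{P,I}(y)$ is an array indexed by the labels of the other $\lz$-vertices of $P$. By Lemma \ref{lem:contract},
\begin{equation}\label{eq:hbound}
\|h_{P,I}(y)\|_{\ell^2}\le\kappa^{2d},\qquad\|h_{P,I}(y)-h'_{P,I}(y)\|_{\ell^2}\le2d\kappa^{2d}\eps .
\end{equation}
Define
\[
\cL w=\Big(|I|^{-\alpha}\int h_{P,I}\,dw\Big)_{P,I},
\]
where $I$ runs over all products of dyadic intervals. We write $\|\cL w\|$ for the supremum of the $\ell^2$ norms of the entries.

Since the paths are regular, integration by parts defines $\cL w$ for every $w\in C^\alpha$ vanishing on the faces $\{x_i=0\}$. It gives $\|\cL w\|\le C(X)\|w\|_{C^\alpha}$, with a constant depending on the $C^1$ norms of the paths. Conversely, the pattern without $\lz$-vertices shows that $\|w\|_{C^\alpha}\le C\|\cL w\|$.

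\begin{proposition}\label{prop:hilbert}
Let $g$ be smooth and Lipschitz, and let $v\in\cV$. There are $T,C_0>0$, depending on the paths only through $\kappa$, with the following property. Let $\alpha'>\alpha$, and let $w,w'\in C^{\alpha'}$ vanish on the faces $\{x_i=0\}$ and satisfy $\|\cL w\|,\|\cL'w'\|\le1$. Then the solutions of \eqref{eq:forced} satisfy, on $[0,T]^d$,
\[
|u|,\ |u'|\le C_0,\qquad|u-u'|\le C_0\big(\eps+\|\cL w-\cL'w'\|\big).
\]
\end{proposition}

\begin{proof}
The fields $w$ and $w'$ are limits in $C^\alpha$ of regular fields. For a fixed regular driver, the solution of \eqref{eq:forced} depends continuously on $w$ in the uniform norm. We may therefore assume that $w$ and $w'$ are regular, with $\|\cL w\|,\|\cL'w'\|\le2$. It remains to verify \eqref{eq:hyp}.

First let $D$ be a short forced diagram in which every block containing a $\lw$-vertex has a dyadic interval. Expand $[D]$ over the labels of the $\lz$-vertices, as in \eqref{eq:ZD}. Each block without a $\lw$-vertex contributes an array $\X^i_{s_c,t_c}$. Each $\lw$-vertex contributes an entry of $\cL w$, multiplied by the product of the sizes of its $d$ blocks. A label which has not already been summed inside some $h_{P,I}$ occurs in at least two of these arrays. There are at most $nd+m$ arrays. Lemma \ref{lem:contract} and a telescoping sum give
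\begin{align*}
|[D]|&\le\kappa^{nd}2^m\omega(D),\\
|[D]-[D]'|&\le(nd+m)\big(\eps+\|\cL w-\cL'w'\|\big)\kappa^{nd}2^m\omega(D).
\end{align*}

Now consider a block which contains a $\lw$-vertex and has an arbitrary interval $[s,t]$. Decompose $(s,t)$ into dyadic intervals $J$, with at most two of each length. Split the integral according to the interval $J$ containing the $\lw$-variable, and apply \eqref{eq:chen} at the two ends of $J$. The block is replaced by at most three short blocks, and the one containing the $\lw$-vertex has interval $J$. There are at most $(N+1)^2$ terms for each $J$. The size of each is at most $(|J|/(t-s))^\alpha$ times the original size, and these factors have a bounded sum over $J$.

Doing this for all $md$ such blocks extends the two bounds to every short forced diagram, at the cost of a factor $C^m$. Since $nd+m\le2^{nd+m}$, we obtain \eqref{eq:hyp} with $R=(2\kappa)^d$, a suitable $L\geq\|v\|_\cV$, and $\eps+\|\cL w-\cL'w'\|$ in place of $\eps$. Apply Theorem \ref{thm:forced}.
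\end{proof}

\begin{lemma}\label{lem:mart}
Let $p\geq2$ satisfy $p(1/2-\alpha)>1$. For each pattern $P$ and dyadic box $I$, let $\tilde h_{P,I}$ be a deterministic $\ell^2$-valued function supported in $I$, with $\|\tilde h_{P,I}\|_\infty\le\eta$. Then for every bounded adapted $\phi$,
\[
\E\sum_{P,I}\ \sup_{s\le t}\Big\|\,|I|^{-\alpha}\int_{[0,s]^d}\tilde h_{P,I}\,\phi\,dW\Big\|^p\le C\eta^p\int_{[0,t]^d}\E|\phi(y)|^p\,dy .
\]
\end{lemma}

\begin{proof}
The dyadic boxes with side lengths $2^{-j_1},\dots,2^{-j_d}$ tile $Q$. By \eqref{eq:BDG}, their total contribution is at most the right side multiplied by $2^{-(j_1+\dots+j_d)(p/2-1-p\alpha)}$. This is summable.
\end{proof}

For bounded adapted $\phi$ write
\[
M(x)=\int_{[0,x]}\phi\,dW,\qquad M^t(x)=M(x_1\wedge t,\dots,x_d\wedge t).
\]
Lemma \ref{lem:mart} holds for any exponent below $1/2$ in place of $\alpha$. Applied to $\one_I$, it shows that almost surely $M\in C^{\alpha'}$ for every $\alpha'<1/2$. By the stochastic Fubini theorem, the entries of $\cL M^t$ are the integrals in Lemma \ref{lem:mart} with $\tilde h=h$. The sum in that lemma is almost surely finite, so $t\mapsto\cL M^t$ is continuous for $\|\cdot\|$.

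\subsection{The non-linear rough term}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Let $\kappa=1+\max_i\dist_2(\mathbf X^i,0)$. Take $T$ and $C_0$ from Proposition \ref{prop:hilbert}, and $p$ as in Lemma \ref{lem:mart}. Let $\tilde\sigma$ be a bounded Lipschitz function equal to $\sigma$ on $[-C_0,C_0]$. Let $\psi\colon[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\emph{Step 1: a modified equation.} For regular paths satisfying \eqref{eq:kappa}, consider on $[0,T]^d$ the system
\begin{equation}\label{eq:modified}
\begin{aligned}
\tilde u(x)&=v(x)+M(x)+\int_{[0,x]}g(\tilde u)\zeta\,dy,& M(x)&=\int_{[0,x]}\phi\,dW,\\
\phi(y)&=\psi(\cN(|y|))\,\tilde\sigma(\tilde u(y)),&\cN(t)&=\sup_{s\le t}\|\cL M^s\| .
\end{aligned}
\end{equation}
For a fixed regular driver, $\tilde u(y)$ is a globally Lipschitz function of $M^{|y|}$ in the uniform norm. Hence $\phi(y)$ is a globally Lipschitz function of the path $(\cL M^s)_{s\le|y|}$. By Lemma \ref{lem:mart}, Picard iteration in $\phi$ gives a unique solution.

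The process $\cN$ is continuous and starts at zero. Once it reaches $1$, the integrand vanishes and $M^t$ stays constant. Therefore $\cN\le1$, and Proposition \ref{prop:hilbert} gives $|\tilde u|\le C_0$. It follows that $\tilde u$ solves \eqref{eq:main} on $[0,S]^d$, where
\[
S=T\wedge\inf\{t:\cN(t)\ge1/2\}.
\]
By local uniqueness, $\tilde u$ agrees there with the solution of \eqref{eq:main}.

\emph{Step 2: stability.} For two families of paths satisfying \eqref{eq:kappa}, put
\[
\mathcal E(t)=\sup_{s\le t}\|\cL M^s-\cL'M'^s\| .
\]
Then $|\cN-\cN'|\le\mathcal E$. The value $\tilde u(y)$ does not change when $M$ is replaced by $M^{|y|}$. Proposition \ref{prop:hilbert} therefore gives
\begin{equation}\label{eq:pathwise}
|\tilde u(y)-\tilde u'(y)|+|\phi(y)-\phi'(y)|\le C\big(\eps+\mathcal E(|y|)\big).
\end{equation}
Write $h\phi-h'\phi'=h(\phi-\phi')+(h-h')\phi'$. By Lemma \ref{lem:mart}, \eqref{eq:hbound} and \eqref{eq:pathwise},
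\[
\E\,\mathcal E(t)^p\le C\eps^p+C\int_0^t\E\,\mathcal E(s)^p\,ds .
\]
Since $\mathcal E\le2$, Gronwall's lemma applies, and we conclude that
\begin{equation}\label{eq:cauchy}
\E\sup_{[0,T]^d}|\tilde u-\tilde u'|^p+\E\sup_{[0,T]}|\cN-\cN'|^p\le C\eps^p .
\end{equation}
The constant depends on the paths only through $\kappa$.

\emph{Step 3: the limit.} Let $X^i_{(k)}\to\mathbf X^i$. By \eqref{eq:cauchy}, the pairs $(\tilde u_{(k)},\cN_{(k)})$ converge uniformly, in $L^p(\Omega)$, to a continuous adapted pair $(u,\cN)$. The limit does not depend on the approximating sequence. Put
\[
\tau=T\wedge\inf\{t:\cN(t)\ge1/4\}.
\]
This is a stopping time, and it is positive because $\cN$ is continuous with $\cN(0)=0$. With probability tending to one, $\cN_{(k)}<1/2$ on $[0,\tau]$. On that event, $u_{(k)}=\tilde u_{(k)}$ on $[0,\tau]^d$ by Step 1. This proves the theorem.
\end{proof}

\section{Connection to one-parameter rough paths}\label{sec:examples}

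\subsection{Lifting H\"older fields}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
We may assume $\beta_0<1$. Let $(\varphi_a)$ be the Faber--Schauder functions vanishing at zero, normalised to have sup norm $1$, and let $j(a)$ be the generation of $\varphi_a$. Generation $0$ consists of the function $t$. Generation $j\ge1$ consists of $2^{j-1}$ hat functions with disjoint supports and slopes $\pm2^j$. We have the uniformly convergent expansion
\[
Z(x)=\sum_{a_1,\dots,a_d}Z_{a_1\dots a_d}\prod_i\varphi_{a_i}(x_i),\qquad|Z_{a_1\dots a_d}|\le C\,2^{-\beta_0\sum_ij(a_i)},
\]
because each coefficient is a signed average of rectangular increments over dyadic boxes.

(1) Put $X_a=2^{-\beta_0j(a)}\varphi_a$. Then
\[
\|X(t)-X(s)\|_{\ell^1}\le C\sum_j2^{-\beta_0j}\min(1,2^j|t-s|)\le C|t-s|^{\beta_0},
\]
and
\begin{equation}\label{eq:B}
Z(x)=\sum_{a_1,\dots,a_d}B_{a_1\dots a_d}\prod_iX_{a_i}(x_i)
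\end{equation}
for a bounded array $B$. By Lemma \ref{lem:LV}, there is a $\dist_1$-Cauchy sequence of regular paths converging to $X$. Inserting such a path in \eqref{eq:B} gives a regular field. Its integral over a diagram of order $n$ is
\[
\sum_{a^1,\dots,a^d\in\N^n}\ \prod_{j=1}^nB_{a^1_j\dots a^d_j}\ \prod_{i=1}^d\ \prod_{c\text{ block of }A_i}\X_{s_c,t_c}(a^i|_c).
\]
This is bounded by $\|B\|_\infty^n$ times the product of the $\ell^1$ norms of the arrays $\X_{s_c,t_c}$. Let $\kappa\ge1$ bound the $\dist_1$-norms of the sequence. As in Section \ref{sec:paths}, a telescoping sum shows that the fields form a Cauchy sequence in $\sZ_R$, for $R=(1+\|B\|_\infty)(2\kappa)^d$. Its limit lifts $Z$.

(2) Fix $\beta<\beta_1<\beta_0-1/4$. Consider the part of the expansion with $j(a_1)=j$ and $j(a_2)=k$, and suppose first that $j\le k$. It equals $\langle X^{jk}(x_1),Y^{jk}(x_2)\rangle$, where for $a$ of generation $j$
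\[
X^{jk}_a=c_{jk}\varphi_a,\qquad Y^{jk}_a=c_{jk}^{-1}\sum_{b:\,j(b)=k}Z_{ab}\varphi_b ,
\]
and $c_{jk}>0$ is arbitrary. The $\beta_1$-H\"older norms of these paths in $\ell^2$ are at most
\[
Cc_{jk}2^{j\beta_1}\qquad\text{and}\qquad Cc_{jk}^{-1}2^{j/2}2^{-(j+k)\beta_0}2^{k\beta_1}.
\]
Since $j/2\le(j+k)/4$, the product of the two bounds is at most $C2^{-(j+k)(\beta_0-\beta_1-1/4)}$. Choose $c_{jk}$ so that the two bounds are equal. For $j>k$, exchange the roles of the two directions.

The bounds are summable over $j$ and $k$. The orthogonal sums of the $X^{jk}$ and of the $Y^{jk}$ are therefore $\beta_1$-H\"older paths $X$ and $Y$ in $\ell^2$, with $Z(x)=\langle X(x_1),Y(x_2)\rangle$. Lift them by Lemma \ref{lem:LV}.
\end{proof}

\subsection{Example: a sheet which is invisible up to a given order}

We use rough paths with non-trivial area, and arrange the areas of the first two directions so that they link the labels $1,\dots,m$ into a single chain.

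\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Choose an odd integer $m=2r+1>n$ with $r\ge1$. In the tensor algebra over $\R^m$ put
\begin{align*}
\eta^1&=e_1+[e_2,e_3]+[e_4,e_5]+\dots+[e_{m-1},e_m],\\
\eta^2&=[e_1,e_2]+[e_3,e_4]+\dots+[e_{m-2},e_{m-1}]+e_m .
\end{align*}
For $i\in\{1,2\}$, the functional $\X^i_{s,t}=\exp((t-s)\eta^i)$ is multiplicative and group-like, and its level $k$ is $O(|t-s|^{k/2})$. It is thus the extension of a weakly geometric $1/2$-H\"older rough path. By (F2) this rough path is a geometric $\beta$-H\"older rough path. For $i\ge3$, let $X^i_a(t)=t$ for all $a\le m$.

Let $\mathbf Z$ be the associated Hilbertian sheet, and let $Z_{(k)}$ be the regular fields obtained from approximating paths in $\R^m$. By (F1) and \eqref{eq:ZD}, the quotients $Z_{(k)}(D)/\omega(D)$ converge uniformly over all diagrams of any fixed order, short or not. The limit $\mathbf Z(D)$ is again given by \eqref{eq:ZD}.

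A word with a non-zero coefficient in $\X^1$ is a concatenation of words occurring in $\eta^1$. It therefore contains the letters $2j$ and $2j+1$ equally often, for $1\le j\le r$. In the same way, a word with a non-zero coefficient in $\X^2$ contains $2j-1$ and $2j$ equally often. In a non-zero term of \eqref{eq:ZD}, all $m$ labels must thus occur equally often. Hence $\mathbf Z(D)=0$ unless the order of $D$ is a multiple of $m$. Since $m>n$, this proves the first assertion.

Now take $f=v=1$. By Theorem \ref{thm:linear}, the solutions converge to the solution $u$ of \eqref{eq:mild}. The measure $v(dy)$ is the Dirac mass at the origin, so $\E u(x)=G(x,0)$. At $x=(t,t,1,\dots,1)$ we get
\[
\E u(x)=1+\sum_{l\ge1}\frac{\langle\X^1_{0,t},\X^2_{0,t}\rangle_{lm}}{((lm)!)^{d-2}},
\]
where $\langle\cdot,\cdot\rangle_{lm}$ is the scalar product of the levels $lm$. A word containing each letter $l$ times is made of $l(r+1)$ words of $\eta^i$, for both $i=1$ and $i=2$. The $l$-th term is therefore a constant multiple of $t^{2l(r+1)}$.

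For $l=1$, a contributing word contains each letter once, and the letters $a$ and $a+1$ are adjacent for every $a<m$. The only such words are $12\cdots m$ and its reversal. In both $(\eta^1)^{r+1}$ and $(\eta^2)^{r+1}$, their coefficients are $1$ and $(-1)^r$ respectively. Hence
\[
\langle\X^1_{0,t},\X^2_{0,t}\rangle_m=\frac{2\,t^{2(r+1)}}{((r+1)!)^2}.
\]
So $\E u(t,t,1,\dots,1)$ is a non-constant power series in $t$. The solution with $Z=0$ has expectation $1$ everywhere, and the two solutions differ.
\end{proof}

\end{document}
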